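\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RP}{\mathbb RP}
\newcommand{\N}{\mathcal N}
\newcommand{\wM}{\widehat M}
\newcommand{\wF}{\widehat F}

\begin{document}

\title{Configuration Spaces are not Simple Homotopy Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{configuration space, diagonal complement, simple homotopy type, lens space, Evens norm}
\subjclass[2020]{Primary 55R80; Secondary 57Q10, 57R80}

\begin{abstract}
For a closed manifold $M$ let $F(M,n)$ and $B(M,n)$ be the spaces of ordered and unordered configurations of $n$ distinct points. In every even dimension at least $4$ we construct arbitrarily large families of simple homotopy equivalent closed orientable manifolds whose configuration spaces, ordered or unordered, have pairwise different homotopy types for every $n\geq 2$. This disproves the conjecture that the homotopy type of a configuration space is determined by the simple homotopy type of the manifold. From dimension $6$ on, the manifolds are also $h$-cobordant and have finite fundamental group. The configuration spaces are distinguished by the Evens norm of a double covering.
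\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $k$, and let $\Delta^d(M,n)\subset M^n$ consist of the tuples in which no point occurs more than $d$ times. The smallest of these diagonal complements is the configuration space
$$F(M,n)=\Delta^1(M,n)=\{(y_1,\ldots,y_n)\in M^n\ |\ y_i\neq y_l\ \hbox{for}\ i\neq l\},$$
and $B(M,n)=F(M,n)/\mathfrak S_n$ is its unordered version. The inclusion $\Delta^d(M,n)\subset M^n$ is an isomorphism on $\pi_i$ for $i\leq kd-2$. Kallel and Saihi \cite{ks} study statements of this kind for polyhedra and for unordered configurations. In such a range the diagonal complement sees only the homotopy type of $M$. The underlying problem, surveyed in \cite{guide}, is to decide how much of $M$ is needed to determine the whole homotopy type of $F(M,n)$.

The loop space of $F(M,n)$ is a homotopy invariant of $M$ by Levitt \cite{levitt}, and so is its stable homotopy type by Aouina and Klein \cite{ak}. For simply connected smooth $M$ the same holds for the real homotopy type \cite{cw,idrissi}, and there are tame models for certain algebraic varieties \cite{ch}. The full homotopy type is invariant when $M$ is $2$-connected and $n=2$ \cite{levitt}, and when $M$ is smooth and $c$-connected with $c\geq \max(2,n)$ \cite{hi}. On the other hand Longoni and Salvatore \cite{ls} showed that the homotopy equivalent lens spaces $L_{7,1}$ and $L_{7,2}$ have inequivalent configuration spaces (see \cite{es} for further lens spaces).

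These two lens spaces have different Reidemeister torsions. This suggests the conjecture, recorded for two points by Raptis and Salvatore \cite{rs}, that \emph{simple homotopy equivalent closed manifolds have homotopy equivalent configuration spaces}. It would explain the example of \cite{ls}, and it contains the simply connected problem as a special case. The analogous statement for the string topology coproduct, which is built from $F(M,2)$ and its boundary, is a theorem of Naef and Safronov \cite{ns}. We show that the conjecture is false.

\begin{theorem}\label{main1}
Let $k\geq4$ be even and let $r\geq 2$. There are closed connected orientable smooth $k$-manifolds $M_1,\ldots,M_r$, all simple homotopy equivalent, such that
$$F(M_i,n)\not\simeq F(M_l,n)\quad\hbox{and}\quad B(M_i,n)\not\simeq B(M_l,n)$$
for all $i\neq l$ and all $n\geq2$. If $k\geq6$, these manifolds have finite fundamental group and are smoothly $h$-cobordant.
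\end{theorem}

Dimension $4$ is the first in which orientable examples can exist, since simple homotopy equivalent closed orientable $3$-manifolds are homeomorphic, by \cite{turaev} and geometrization.

The manifolds are explicit. Throughout the paper $m\geq3$ and $j\geq1$ are odd integers, $k=j+3$, $\zeta=\exp(\pi\sqrt{-1}/m)$, and
$$D=\langle t,s\ |\ t^{2m}=s^2=1,\ sts=t^{-1}\rangle$$
is the dihedral group of order $4m$. For integers $a,b$ prime to $2m$, let $D$ act on $\wM=S^3\times S^j\subset\C^2\times\R^{j+1}$ by
\begin{equation}\label{action}
t(z_1,z_2,v)=(\zeta^az_1,\zeta^bz_2,v),\qquad s(z_1,z_2,v)=(\bar z_1,\bar z_2,-v).
\end{equation}
The action is free and factors through $SO(4)\times SO(j+1)$. Hence $M(a,b)=\wM/D$ is a closed orientable $k$-manifold. It fibers over $\RP^j$ with fiber the lens space $L(a,b)=S^3/\langle t\rangle$. When $ab\equiv1 \pmod{2m}$ it is simple homotopy equivalent to $M(1,1)$ (Proposition \ref{simple}).

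\begin{theorem}\label{main2}
Fix $m$, $j$ and $n\geq 2$, and let $M=M(a,b)$, $M'=M(a',b')$. Suppose that $F(M,n)\simeq F(M',n)$ or that $B(M,n)\simeq B(M',n)$. Then for every divisor $e$ of $m$,
$$a\equiv\pm b \pmod e\quad\Longleftrightarrow\quad a'\equiv\pm b'\pmod e .$$
\end{theorem}

\begin{example}
Take $m=7$ and $j=1$. Then $M(1,1)$ and $M(3,5)$ are the mapping tori of complex conjugation on $L_{14,1}$ and $L_{14,3}$. These $4$-manifolds are simple homotopy equivalent, and their configuration spaces differ for every $n\geq2$.
\end{example}

\begin{remark}
The manifolds of Theorem \ref{main1} have Euler characteristic zero. For $k\geq6$, the product formula for torsion and the $s$-cobordism theorem therefore make the powers $M_1^n,\ldots,M_r^n$ diffeomorphic for each $n\geq2$. The difference appears only when the diagonals are removed. Our argument does not cover odd dimensions, or the spaces $\Delta^d(M,n)$ with $d\geq2$.
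\end{remark}

The proof takes place in degree $k-1$, just above the range in which $F(M,n)$ looks like $M^n$. On a suitable finite cover of $F(M,2)$ there are cohomology classes of this degree dual to chains which rotate one lift of the diagonal into another. The use of such chains is due to Longoni and Salvatore, who computed their Massey products. We apply a different operation to them, the multiplicative transfer or ``norm'' of Evens \cite{evens}. The Whitehead torsion of our equivalence is that of the fibers multiplied by $\chi(\RP^j)=0$. The norm is a linking number in the fiber multiplied by the mod $2$ Euler number of the tangent bundle of $\RP^j$ \emph{twisted by the tautological line}, and this number is $1$.

Section \ref{prelim} recalls residues and norms, and \S\ref{bundles} constructs the simple homotopy equivalences and the $h$-cobordisms. The norm is computed in \S\ref{two} for two points and in \S\ref{many} for any number of points. In \S\ref{groups} we show that every homotopy equivalence respects the coverings used. The last two sections prove the theorems.

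\section{Preliminaries}\label{prelim}

Homology and cohomology have coefficients in $\F$ unless others are displayed.

\subsection{Residues}
Let $E$ be a closed $q$-manifold. Let $\Sigma\subset E$ be a subpolyhedron which is a finite union of closed connected submanifolds $\Sigma_i$ of codimension $r$, any two meeting in codimension at least $r+2$. We identify $H^*(E-\Sigma)$ with $H_{q-*}(E,\Sigma)$ by duality. The sequence of the pair $(E,\Sigma)$ gives an exact sequence
\begin{equation}\label{residue}
H^{r-1}(E)\longrightarrow H^{r-1}(E-\Sigma)\longrightarrow H_{q-r}(\Sigma)=\bigoplus_i\F\,[\Sigma_i].
\end{equation}
The coefficient of $[\Sigma_i]$ in the image of a class $u$ is the \emph{residue} of $u$ along $\Sigma_i$. It is the value of $u$ on a small sphere linking $\Sigma_i$.

If $g$ is an automorphism of odd order of an $\F$-vector space $V$, then there is a natural splitting
\begin{equation}\label{split}
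V=V^g\oplus(1+g)V .
\end{equation}

\subsection{The norm of a double covering}
Let $p:Y'\to Y$ be a double covering of manifolds with deck involution $\sigma$. Choose an equivariant map $\xi:Y'\to S^\infty$. The \emph{norm} of $u\in H^r(Y')$ is the class $\N(u)\in H^{2r}(Y)$ obtained by pulling back Steenrod's external square of $u$ along
$$Y\longrightarrow S^\infty\times_{\Z/2}(Y'\times Y'),\qquad [y]\longmapsto[\xi(y),y,\sigma y].$$
The same definition gives $\N:H^r(Y',O)\to H^{2r}(Y,O/\sigma)$ for an invariant open set $O$. We use the following standard properties, which come from those of the external square (\cite[Chapter VII]{se}; see also \cite{evens,fm}).
\begin{enumerate}
\item[(N1)] $\N$ is natural for maps of double coverings, absolute or relative.
\item[(N2)] $p^*\N(u)=u\cup\sigma^*u$.
\item[(N3)] $\N(u\cup v)=\N(u)\cup\N(v)$, where $v$ may be a relative class.
\item[(N4)] $\N(u+v)=\N(u)+\N(v)+p_!(u\cup\sigma^*v)$, where $p_!$ is the transfer.
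\end{enumerate}

\subsection{The dihedral group}
The center of $D$ is generated by $c=t^m$, and its elements of odd order form the subgroup $\langle t^2\rangle$. Two reflections $t^is$ and $t^ls$ are conjugate exactly when $i\equiv l\pmod 2$. All irreducible characters of $D$ are real, and some are faithful.

\section{Lens Space Bundles over Projective Spaces}\label{bundles}

In this section $ab\equiv1\pmod{2m}$. Adding $2m$ to $b$ does not change the action \eqref{action}, so we may assume that $ab\equiv1\pmod{4m}$. Write $L=L(1,1)$ and $L'=L(a,b)$.

The self-map of $S^3$ which multiplies the argument of $z_1$ by $a$ and that of $z_2$ by $b$ has degree $ab$. It is $D$-equivariant from the action with weights $(1,1)$ to the action with weights $(a,b)$. Each reflection fixes a great circle in $S^3$. These circles are disjoint, and $D$ acts freely on their complement. Since $a$ and $b$ are odd, our map sends each fixed circle diffeomorphically to the corresponding one.

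By altering the map equivariantly on a free orbit of small balls, we can change its degree by any multiple of $4m$. We choose the degree to be $1$. Passing to quotients gives a homotopy equivalence
$$\varphi:L\longrightarrow L'$$
which commutes with complex conjugation and restricts to a diffeomorphism between its fixed sets.

\begin{proposition}\label{simple}
If $ab\equiv1\pmod{2m}$, then $M(1,1)$ and $M(a,b)$ are simple homotopy equivalent.
\end{proposition}

\begin{proof}
We have $M(1,1)=L\times_{\Z/2}S^j$ and $M(a,b)=L'\times_{\Z/2}S^j$. The map $\varphi\times\mathrm{id}$ induces a homotopy equivalence $\Phi$ between them over $\RP^j$. Triangulate $L$ and $L'$ equivariantly, make $\varphi$ cellular by an equivariant homotopy, and give both bundles the product cell structures.

Filter the bundles by the preimages of $\RP^0\subset\cdots\subset\RP^j$. On the $i$-th filtration quotient of the chain complexes of the universal covers, $\Phi$ is the chain map of $\varphi$, shifted by $i$ and induced along $\iota:\pi_1L'\to\pi_1M(a,b)$. Additivity of torsion \cite{cohen} gives
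$$\tau(\Phi)=\sum_{i=0}^j(-1)^i\iota_*\tau(\varphi),$$
and this is zero because $j$ is odd.
\end{proof}

The next proof is an equivariant form of the argument of Mazur and Milnor for products of lens spaces with spheres (see \cite{milnor}).

\begin{proposition}\label{hcob}
If $ab\equiv1\pmod{2m}$ and $j\geq3$, then $M(1,1)$ and $M(a,b)$ are smoothly $h$-cobordant.
\end{proposition}

\begin{proof}
Let $C\subset L$ and $C'\subset L'$ be the fixed sets of conjugation. They are unions of circles. Let $\Z/2$ act on $\R^{j+1}$ by $-1$, so that the fixed set in $L'\times\R^{j+1}$ is $C'\times0$.

We first deform $(\varphi,0):L\to L'\times\R^{j+1}$ to an equivariant smooth embedding. An invariant tubular neighborhood of $C$ has the form $C\times\R^2$, with involution $(y,v)\mapsto(y,-v)$. After an equivariant homotopy the map is given near $C$ by $(y,v)\mapsto(\varphi(y),v)$, where $\R^2\subset\R^{j+1}$. This is an embedding near $C$. Elsewhere the involution of $L$ is free. Since $j+4\geq7$, general position makes the rest of $L$ miss $C'\times0$, and then makes the induced map on the free parts of the orbit spaces an embedding.

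Let $\nu$ be the normal bundle of the resulting embedding. Over $C$ the involution acts on $\nu$ by $-1$. The tensor product of $\nu$ with the sign representation is therefore pulled back from the orbit space $S^3/D$. This orbit space is a closed $3$-manifold. It is simply connected by Armstrong's theorem \cite{armstrong}, as $D$ is generated by elements with fixed points. So it is a homotopy $3$-sphere, and all vector bundles over it are trivial. Hence a closed invariant tubular neighborhood $T$ of $L$ is equivariantly diffeomorphic to the product of $L$ with the unit ball of $\R^{j+1}$.

Let $T'$ be the product of $L'$ with a ball so large that $T$ lies in the interior of $T'$, and put $W=T'-\mathrm{int}\,T$. The inclusion $T\subset T'$ is a homotopy equivalence and the codimension $j+1$ is at least $3$. Thus $W$ and its two boundary components all have the fundamental group of $L'$. Excision in the universal covers shows that $\partial T\subset W$ is a homotopy equivalence, and duality gives the same for $\partial T'$. The involution is free on $W$ because $C'\times0\subset \mathrm{int}\,T$. The quotient of $W$ is the required $h$-cobordism.
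\end{proof}

\section{The Norm and the Case of Two Points}\label{two}

Now $a$ and $b$ are any integers prime to $2m$, and $M=M(a,b)$. The preimage of the diagonal of $M^2$ in $\wM^2$ is the disjoint union of the graphs $\Gamma_h=\{(y,hy)\}$, $h\in D$. The group $D^2$ permutes them by
\begin{equation}\label{graphs}
(h_1,h_2)\,\Gamma_h=\Gamma_{h_2hh_1^{-1}}.
\end{equation}
In $D^2$ put
$$H=\langle(t,t)\rangle,\qquad\sigma=(s,ts),\qquad G=H\cup\sigma H,\qquad g=(1,t^2).$$
Then $G$ is a subgroup, isomorphic to $D$ by the first projection, and $g$ centralizes $H$. Let $E'=\wM^2/H$ and $E=\wM^2/G$, and let $\Sigma'\subset E'$ and $\Sigma\subset E$ be the images of the union of the graphs. The spaces
$$Y'=E'-\Sigma'\quad\hbox{and}\quad Y=E-\Sigma$$
are finite covers of $F(M,2)$. We study the norm of the double covering $Y'\to Y$.

Let $P=(S^3\times S^3)/H$, so that $E'=P\times S^j\times S^j$. For $x\in\Z/2m$ let
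$$A_x=\{[z,t^xz]\ |\ z\in S^3\}\subset P,\qquad A=\coprod_xA_x,\qquad P^\circ=P-A.$$
The first projection makes $P$ an $S^3$-bundle over $L(a,b)$, and each $A_x$ is a section. So $A_x\subset P$ is an isomorphism on homology in degrees at most $2$. We write $\alpha$ for the nonzero class in $H^1(P)$.

Let $\Lambda$ be the diagonal of $S^j\times S^j$. The components of $\Sigma'$ are the $2m$ manifolds $A_x\times\Lambda$, together with two more, one for each conjugacy class of reflections, which lie over the antidiagonal. The involution $\sigma$ is antipodal on both factors $S^j$, and on $P$ we have
$$\sigma A_x=A_{1-x},\qquad gA_x=A_{x+2}.$$

The subset $P^\circ\times\Lambda$ is a properly embedded submanifold of $Y'$ of codimension $j$. For $\beta\in H^2(P^\circ)$ let
$$\beta^\sharp\in H^{k-1}(Y')$$
be the Gysin image of $\beta\times1$. Dually, $\beta^\sharp$ is the cross product of $\beta\in H_4(P,A)$ with $[\Lambda]$. Hence $\beta\mapsto\beta^\sharp$ commutes with $g$, and the residue of $\beta^\sharp$ along $A_x\times\Lambda$ equals the residue $r_\beta(x)$ of $\beta$ along $A_x$.

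Fix $v_0\in S^j$ and define $\lambda:(P,A)\to(E,\Sigma)$ by $\lambda(y)=[y,v_0,v_0]$. It induces
$$\lambda_*:H^4(P^\circ)=H_2(P,A)\longrightarrow H_2(E,\Sigma)=H^{2k-2}(Y).$$
Since $\lambda(\sigma y)=[y,-v_0,-v_0]$, a path from $v_0$ to $-v_0$ gives a homotopy of maps of pairs from $\lambda$ to $\lambda\sigma$. Thus
\begin{equation}\label{lambdasigma}
\lambda_*\sigma_*=\lambda_* .
\end{equation}

\begin{lemma}\label{fiber}
For $\beta\in H^2(P^\circ)$ we have $\N(\beta^\sharp)=\lambda_*(\beta\cup\sigma^*\beta)$. This expression is additive in $\beta$.
\end{lemma}

\begin{proof}
Let $V\subset S^j\times S^j$ be the complement of the antidiagonal, and let $\theta\in H^j(V,V-\Lambda)$ be the Thom class. Its norm lies in
$$H^{2j}(V/\sigma,(V-\Lambda)/\sigma)\cong H_0(\Lambda/\sigma)=\F .$$
We claim that $\N(\theta)\neq0$. By excision $\theta$ maps to $\mu_1+\mu_2\in H^j(S^j\times S^j)$, where $\mu_i$ is the generator coming from the $i$-th factor. By (N1) the class $\N(\mu_i)$ is pulled back from $H^{2j}(\RP^j)=0$. By (N4), $\N(\mu_1+\mu_2)$ is then the transfer of $\mu_1\cup\mu_2$. This is the class dual to a point of $(S^j\times S^j)/\sigma$, which proves the claim. So $\N(\theta)$ is the image of the Thom class of the point $[v_0,v_0]$.

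The set $P^\circ\times V$ is an invariant open neighborhood of $P^\circ\times\Lambda$ in $Y'$. The class $\beta^\sharp$ comes by excision from the relative class $\beta\times\theta$ on this neighborhood. By (N1) and (N3), $\N(\beta^\sharp)$ comes in the same way from $\N(\beta\times1)\cup\N(1\times\theta)$. The second factor is the image of the Thom class of the fiber $\lambda(P^\circ)$ of the bundle $(P^\circ\times V)/\sigma\to V/\sigma$. By (N2) the first factor restricts on this fiber to $\beta\cup\sigma^*\beta$. The formula follows.

The cross term for a sum $\beta+\beta'$ is $\lambda_*(1+\sigma^*)(\beta\cup\sigma^*\beta')$, which vanishes by \eqref{lambdasigma}.
\end{proof}

For $R\in H_2(P,A)$, let $\rho_R(x)\in\F$ be the component of $\partial R$ in $H_1(A_x)=\F$. The map $H_2(A)\to H_2(P)$ is onto. So $R\mapsto\rho_R$ identifies $H_2(P,A)$ with the functions $\Z/2m\to\F$ of sum zero, and $\sigma$ acts by $x\mapsto1-x$.

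\begin{lemma}\label{kappa}
There is a nonzero class $\kappa\in H^{2k-2}(Y)$ such that for every $\sigma$-invariant $R\in H_2(P,A)$,
$$\lambda_*R=\Big(\sum_{x\ \mathrm{even}}\rho_R(x)\Big)\,\kappa .$$
\end{lemma}

\begin{proof}
Let $K$ be the class for which $\rho_K$ has support $\{0,1\}$, and put $\kappa=\lambda_*K$. The involution $x\mapsto1-x$ exchanges even and odd residues. If the sum in the statement is $0$, the restriction of $\rho_R$ to the even residues defines a class $R'$ with $R=R'+\sigma_*R'$, and $\lambda_*R=0$ by \eqref{lambdasigma}. If the sum is $1$, the same argument applies to $R+K$. This proves the formula.

It remains to see that $\kappa\neq0$. An element of $G-H$ has the form $(t^is,t^{i+1}s)$, and its two entries are not conjugate. By \eqref{graphs} it preserves no graph. Hence the double covering $E'\to E$ has a section over $\Sigma$. Let $\varepsilon\in H^0(\Sigma')$ be the characteristic function of the image of such a section. The covering and the section define a class $w\in H^1(E,\Sigma)$ whose pullback to $(E',\Sigma')$ is the coboundary $\delta\varepsilon$.

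The homomorphism $G\to\Z/2$ with $(t,t)\mapsto1$ and $\sigma\mapsto0$ defines a class $\bar\alpha\in H^1(E)$ with $\lambda^*\bar\alpha=\alpha$. Therefore
$$\langle w\cup\bar\alpha,\kappa\rangle=\langle\varepsilon\cup\alpha,\partial K\rangle=\varepsilon(A_0\times\Lambda)+\varepsilon(A_1\times\Lambda)=1,$$
because $\sigma$ exchanges these two components of $\Sigma'$.
\end{proof}

Let $\mathcal R$ be the space of functions $\Z/2m\to\F$ which sum to zero over the even residues and also over the odd residues. Define $f_m:\Z/2m\to\F$ by
\begin{equation}\label{f}
f_m(x)=\Big\lfloor\frac{a(2x-1)}{2m}\Big\rfloor+\Big\lfloor\frac{b(2x-1)}{2m}\Big\rfloor \pmod 2 .
\end{equation}

\begin{proposition}\label{formula}
Every element of $\mathcal R$ is the residue function $r_\beta$ of some $\beta\in H^2(P^\circ)$. Whenever $r_\beta\in\mathcal R$,
$$\N(\beta^\sharp)=\Big(\sum_xr_\beta(x)f_m(x)\Big)\,\kappa .$$
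\end{proposition}

\begin{proof}
The torus $\mathbb T=S^1\times S^1$ acts on $S^3\subset \C^2$ and contains $t=(\zeta^a,\zeta^b)$. A path $\gamma=(\gamma_1,\gamma_2)$ in $\mathbb T$ from $t^x$ to $t^y$ defines a $4$-chain
$$S_\gamma:L(a,b)\times[0,1]\longrightarrow P,\qquad([z],\eta)\longmapsto[z,\gamma(\eta)z],$$
with boundary $A_x+A_y$. For $x\neq y$ the residue function of its dual class has support $\{x,y\}$. Such functions with $x\equiv y\pmod2$ span $\mathcal R$, which proves the first statement.

By Lemma \ref{fiber} both sides of the formula are additive. So we may assume that $r_\beta$ has support $\{x,y\}$, where $x\neq y$ have the same parity. Then $x,y,1-x,1-y$ are distinct. By \eqref{residue}, $\beta$ differs from the dual of some $S_\gamma$ by a class from $H^2(P)$. In particular $\beta$ extends over every component of $A$ except $A_x$ and $A_y$. Likewise $\beta'=\sigma^*\beta$ extends over every component except $A_{1-x}$ and $A_{1-y}$.

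Let $R=\beta\cup\beta'$, a $\sigma$-invariant element of $H_2(P,A)$. The function $\rho_R$ vanishes outside the four indices above. Near $A_x$ the class $\beta'$ extends and $\beta$ has residue $1$, so the component of $\partial R$ in $A_x$ is $\beta'\cap[A_x]$. The same holds at $A_y$. As $\rho_R$ is symmetric,
\begin{equation}\label{link}
\sum_{i\ \mathrm{even}}\rho_R(i)=\rho_R(x)+\rho_R(y)=\langle\alpha\cup\beta',[A_x]+[A_y]\rangle .
\end{equation}
The cycle $A_x+A_y$ bounds in $P$, so the right side is unchanged if we add to $\beta'$ a class from $H^2(P)$. We may thus take $\beta'$ to be dual to $S_\gamma$, where $\gamma$ is a generic smooth path from $t^{1-x}$ to $t^{1-y}$.

The point $S_\gamma([z],\eta)$ lies on $A_x$ exactly when $\omega=t^{-x}\gamma(\eta)\in\mathbb T$ fixes $z$. By genericity $\omega\neq1$. So one coordinate $\omega_i$ equals $1$, the other coordinate $\omega_l$ does not, and $z$ lies on the $i$-th coordinate circle. The intersection is transverse. Indeed, varying $\eta$ moves $\omega z-z$ in the direction of that circle, while in the normal direction the derivative of $\omega z-z$ is multiplication by $\omega_l-1\neq0$. The image of a coordinate circle generates $\pi_1L(a,b)$, so $\alpha$ takes the value $1$ on it. Hence $\langle\alpha\cup\beta',[A_x]\rangle$ counts the passages of $\gamma_1$ through $\zeta^{ax}$ and of $\gamma_2$ through $\zeta^{bx}$.

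It follows that the contribution of $\gamma_1$ to \eqref{link} is $1$ exactly when the pairs
$$\{\zeta^{ax},\zeta^{ay}\}\quad\hbox{and}\quad\{\zeta^{a(1-x)},\zeta^{a(1-y)}\}$$
separate each other on the circle. These pairs are mirror images in the line of argument $\pi a/2m$. They separate each other exactly when $\zeta^{ax}$ and $\zeta^{ay}$ lie on opposite sides of this line. The angle from the line to $\zeta^{ax}$ is $\pi a(2x-1)/2m$, so the side is given by the parity of $\lfloor a(2x-1)/2m\rfloor$. The same applies to $\gamma_2$ with $b$ in place of $a$. Thus \eqref{link} equals $f_m(x)+f_m(y)$, and Lemmas \ref{fiber} and \ref{kappa} complete the proof.
\end{proof}

\section{The Case of More Points}\label{many}

For $n\geq2$ let $\wF_n\subset\wM^n$ be the preimage of $F(M,n)$. It is a regular covering with group $D^n$. Put
$$H_n=H\times D^{n-2},\qquad G_n=G\times D^{n-2},\qquad Y'_n=\wF_n/H_n,\qquad Y_n=\wF_n/G_n .$$
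The coverings $Y_n'\to Y_n\to F(M,n)$ are pulled back from $Y'\to Y\to F(M,2)$ along the projection to the first two points. We regard $\sigma$ and $g$ as elements of $D^n$. Then $g$ acts on $Y'_n$ with order $m$, and we define
$$U=(1+g)H^{k-1}(Y'_n).$$

\begin{proposition}\label{npoints}
There is a $g$-equivariant isomorphism $U\to\mathcal R$, $u\mapsto r_u$, such that
$$\N(u)=0\quad\Longleftrightarrow\quad\sum_xr_u(x)f_m(x)=0 .$$
\end{proposition}

\begin{proof}
The space $Y'_n$ is obtained from the closed manifold $E'\times M^{n-2}$ by removing connected submanifolds of codimension $k$. They are
\begin{enumerate}
\item[(i)] the $2m$ manifolds $A_x\times\Lambda\times M^{n-2}$;
\item[(ii)] the products with $M^{n-2}$ of the other two components of $\Sigma'$;
\item[(iii)] one diagonal for each pair of points other than the first two.
\end{enumerate}
The element $g$ permutes those of type (i) by $x\mapsto x+2$ and preserves each of the others. On $E'\times M^{n-2}$ it is homotopic to the identity, through the action of $\mathbb T$ on the second factor $S^3$. By \eqref{residue} and \eqref{split}, the residues along the submanifolds (i) give an injection $u\mapsto r_u$ of $U$ into $(1+g)\F^{\Z/2m}=\mathcal R$.

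Given $r\in\mathcal R$, Proposition \ref{formula} and \eqref{split} provide $\beta\in(1+g)H^2(P^\circ)$ with $r_\beta=r$. The pullback $u$ of $\beta^\sharp$ to $Y'_n$ lies in $U$ and has $r_u=r$. So $U\cong\mathcal R$. By (N1) and Proposition \ref{formula}, $\N(u)$ is $\sum_xr(x)f_m(x)$ times the pullback of $\kappa$ to $Y_n$.

This pullback is nonzero. Indeed $\chi(M)=0$, so $M$ has a nowhere vanishing vector field. Placing $n-2$ new points along this field, very close to the second point, defines a section of $F(M,n)\to F(M,2)$, and hence one of $Y_n\to Y$.
\end{proof}

\section{Fundamental Groups}\label{groups}

A homotopy equivalence of configuration spaces need not respect the diagonals or the projections. We show that it nevertheless respects the coverings of \S\ref{many}, up to symmetries.

Let $M=M(a,b)$ and $M'=M(a',b')$, with the same $m$ and $j$. Both have fundamental group $\pi=D$ if $j\geq3$. If $j=1$, both have fundamental group
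$$\pi=\langle t,s\ |\ t^{2m}=1,\ sts^{-1}=t^{-1}\rangle,$$
and $\wM$ corresponds to the subgroup $\langle s^2\rangle$. Since $k\geq3$, the fundamental groups of $F(M,n)$ and $B(M,n)$ are $\pi^n$ and $\pi^n\rtimes\mathfrak S_n$ (see \cite[\S2]{ks}).

\begin{lemma}\label{lift}
A homotopy equivalence $B(M,n)\to B(M',n)$ lifts to a homotopy equivalence $F(M,n)\to F(M',n)$. Any homotopy equivalence $F(M,n)\to F(M',n)$ lifts to one between the coverings $\wF_n$, equivariant with respect to some automorphism $\phi$ of $D^n$.
\end{lemma}

\begin{proof}
We must show that the subgroups defining these coverings are characteristic.

A finite normal $2$-subgroup of $\pi^n\rtimes\mathfrak S_n$ commutes with the normal subgroup $\langle t^2\rangle^n$, which has odd order. So it lies in the abelian group $\langle t,s^2\rangle^n$, and hence in $\langle c\rangle^n$. Thus $\langle c\rangle^n$ is the largest finite normal $2$-subgroup. Its centralizer is $\pi^n$, which is therefore characteristic.

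If $j\geq3$, then $\wF_n$ is the universal cover. If $j=1$, it corresponds to $\langle s^2\rangle^n$. As $m$ is odd, this is the intersection of the center $\langle c,s^2\rangle^n$ of $\pi^n$ with the subgroup $\langle t^2,s^2\rangle^n$ generated by all squares.
\end{proof}

We are free to compose the lifted equivalence with a permutation of the points and with a deck transformation. This composes $\phi$ with a permutation of the factors of $D^n$ and with an inner automorphism.

\begin{proposition}\label{rigid}
After such a change, $\phi(H_n)=H_n$ and $\phi(G_n)=G_n$.
\end{proposition}

\begin{proof}
The automorphism $\phi$ carries the representation $H_{k-1}(\wF_n;\C)$ for $M$ to the one for $M'$. The group $D^n$ acts trivially on $H_*(\wM^n;\C)$. So this representation has the same nontrivial irreducible constituents, with multiplicities, as $H_k(\wM^n,\wF_n;\C)$. By duality the latter has a basis indexed by the removed submanifolds $\{y_l=hy_i\}$, where $i<l$ and $h\in D$. The group permutes them as in \eqref{graphs} and preserves their natural orientations. Now $\C[D]=\bigoplus_\chi\chi\otimes\chi$ as a representation of $D^2$, with $\chi$ running over the irreducible representations of $D$. Hence, for both $M$ and $M'$, the nontrivial constituents are the representations
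$$\chi_{il}(h_1,\ldots,h_n)=\chi(h_i)\otimes\chi(h_l),\qquad i<l,\quad\chi\neq1 ,$$
and $\phi$ permutes them.

If $\chi$ is faithful, the kernel of $\chi_{il}$ is
$$K_{il}=\{(h_1,\ldots,h_n)\ |\ h_i=h_l\in\langle c\rangle\},$$
which has index $|D|^2/2$. If $\chi$ is not faithful, the kernel has index at most $|D|^2/4$. So $\phi$ permutes the subgroups $K_{il}$, and after permuting the points we have $\phi(K_{12})=K_{12}$.

The constituents $\chi_{il}$ which are trivial on $K_{12}$ are exactly the $\chi_{12}$. Consequently $\phi$ preserves the character of $1\oplus\bigoplus_{\chi\neq1}\chi_{12}$, which is
$$\psi(h_1,\ldots,h_n)=\#\{h\in D\ |\ h_2hh_1^{-1}=h\}.$$
This number is nonzero if and only if $h_1$ and $h_2$ are conjugate.

The group $H_n$ is generated by $K_{12}$ and $q=(t^2,t^2,1,\ldots,1)$. The element $\phi(q)$ has order $m$, both in $D^n$ and modulo $K_{12}$, and $\psi(\phi(q))\neq0$. Its first two entries are therefore $t^{2i}$ and $t^{\pm2i}$ with $i$ prime to $m$. Conjugating by $s$ in the second factor if necessary, we obtain $\phi(H_n)=H_n$.

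Since $\phi(\sigma)$ conjugates $\phi(q)$ to its inverse, its first two entries are reflections $t^is$ and $t^ls$. They are not conjugate, because $\psi(\phi(\sigma))=\psi(\sigma)=0$. So $l-i$ is odd. Conjugation by $t$ in the second factor preserves $H_n$ and adds $2$ to $l$. We can thus arrange that $l=i+1$, which means that $\phi(\sigma)\in\sigma H_n$.
\end{proof}

\section{Proof of Theorem \ref{main2}}

For a positive divisor $e$ of $m$, let $U_e\subset U$ be the subspace fixed by $g^e$.

\begin{lemma}\label{arith}
The norm vanishes identically on $U_e$ if and only if $a\equiv\pm b\pmod e$.
\end{lemma}

\begin{proof}
Write $m=ee'$. Under Proposition \ref{npoints}, $U_e$ corresponds to the functions in $\mathcal R$ of period $2e$. As $e'$ is odd, these are the pullbacks of the functions on $\Z/2e$ with zero sum on each parity class. So $\N$ vanishes on $U_e$ if and only if
$$\bar f(x)=\sum_{l=0}^{e'-1}f_m(x+2el)$$
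is constant on each parity class of $\Z/2e$.

Put $y=a(2x-1)/2m$. The integers $2al$, $0\leq l<e'$, represent all residues modulo $e'$. Hermite's identity $\sum_{l=0}^{e'-1}\lfloor y+l/e'\rfloor=\lfloor e'y\rfloor$ shows that $\sum_l\lfloor y+2al/e'\rfloor$ differs from $\lfloor a(2x-1)/2e\rfloor$ by an integer independent of $x$. The same holds for $b$. Thus $\bar f$ is, up to an additive constant, the function $f_e$ defined by \eqref{f} with $e$ in place of $m$. Since $f_e(1-x)=f_e(x)$, the norm vanishes on $U_e$ if and only if $f_e$ is constant.

If $a\equiv\pm b\pmod e$, then $b=\pm a+2el$ for some $l$, as $a$, $b$ and $e$ are odd. The number $a(2x-1)/2e$ is never an integer, and it follows that $f_e$ is constant.

For the converse, let $I_a\subset\Z/2e$ be the set of $x$ for which $\lfloor a(2x-1)/2e\rfloor$ is even. It is the preimage, under multiplication by $a$, of a set of $e$ consecutive residues. Translation by $l$ therefore moves exactly $\|al\|$ elements out of $I_a$, and as many out of its complement. Here $\|\cdot\|$ is the distance to $0$ in $\Z/2e$. If $f_e$ is constant, then $I_b$ is $I_a$ or its complement, so $\|al\|=\|bl\|$ for all $l$. Taking $l=a^{-1}$ gives $b\equiv\pm a\pmod{2e}$.
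\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{lift} and Proposition \ref{rigid}, either hypothesis gives a homotopy equivalence from the double covering $Y'_n\to Y_n$ of $M$ to that of $M'$. By (N1) it commutes with the norm.

The elements of odd order in $D^n$ form the subgroup $\langle t^2\rangle^n$, which is preserved by $\phi$. This subgroup normalizes $H_n$ and acts on $Y'_n$ through the cyclic group $\langle g\rangle$ of order $m$. So the equivalence carries $g$ to a generator of $\langle g\rangle$, and it matches the subspaces $U_e$ of the two manifolds. The theorem follows from Lemma \ref{arith}.
\end{proof}

\section{Proof of Theorem \ref{main1}}

Put $j=k-3$, and let $m=p_1\cdots p_r$ be a product of distinct primes $p_i\geq7$. For each $i$ choose an odd integer $a_i$ with
$$a_i\equiv2\pmod{p_i},\qquad a_i\equiv1\pmod{p_l}\quad\hbox{for}\ l\neq i .$$
Choose $b_i$ with $a_ib_i\equiv1\pmod{2m}$, and let $M_i=M(a_i,b_i)$.

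By Proposition \ref{simple} each $M_i$ is simple homotopy equivalent to $M(1,1)$. If $k\geq6$, it has fundamental group $D$ and is $h$-cobordant to $M(1,1)$ by Proposition \ref{hcob}.

The congruence $a_i\equiv\pm b_i\pmod{p_l}$ is equivalent to $a_i^2\equiv\pm1\pmod{p_l}$. It holds for $l\neq i$. It fails for $l=i$, since $4\not\equiv\pm1$ modulo a prime greater than $5$. Theorem \ref{main2}, applied with $e=p_i$, shows that $F(M_i,n)\not\simeq F(M_l,n)$ and $B(M_i,n)\not\simeq B(M_l,n)$ whenever $i\neq l$ and $n\geq2$. \qed

\end{document}
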